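\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\n}{\mathfrak n}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[Automorphic $L$-values at large height]{Automorphic $L$-values at large height: wave packets and lattice counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The approximate functional equation expresses the value at height $t$ of an $L$-function of degree $n$ as a sum of about $t^{n/2}$ terms. Vishe found a faster way to compute this value for modular forms, and posed the problem of doing the same for $\GL_n$. In this paper, I solve that problem in every degree. For a fixed cuspidal representation $\pi$ of $\GL_n$ over $\QQ$, the value $L(\frac12+it,\pi)$ can be computed to any polynomial accuracy in $t^{n(n-1)/(2n-1)+\epsilon}$ operations, from $t^\epsilon$ values of one cusp form. The saving exceeds $t^{1/4}$ for all $n$.
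\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Outline}

\subsubsection{} Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$ over $\QQ$, with standard $L$-function $L(s,\pi)=\sum_m\lambda(m)m^{-s}$. We keep $\pi$ fixed and move up the critical line. The approximate functional equation writes $L(\frac12+it,\pi)$ as a sum of about $t^{n/2}$ terms. Estimating these terms one by one gives the convexity bound, and adding them up gives the standard method of computing the value \cite{Rubinstein}. Nelson \cite{Nelson} has improved the bound by a power of $t$ in every degree. The corresponding question about the computation is the following.
\begin{quote}
Can a single value $L(\frac12+it,\pi)$ be computed in $O(t^{n/2-\eta})$ operations, for some $\eta>0$?
\end{quote}

For the Riemann zeta function, the exponent $\frac12$ was lowered to $\frac38$ by Sch\"onhage \cite{Schonhage}, and then to $\frac13$ and $\frac4{13}$ by Heath-Brown and Hiary; see \cite{Hiary}. For $n=2$, Vishe \cite{Vishe} obtained the exponent $\frac78$, and singled out the extension to $\GL_n$ as an open problem \cite[\S~1.1]{Vishe}. For cuspidal representations with $n\ge3$, I know of no published exponent below $\frac n2$. The methods of Odlyzko--Sch\"onhage \cite{OS} and Booker \cite{Booker} reduce the average cost of many values, but not the cost of one.

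The goal of this paper is to answer the question for all $n\ge 2$, with the exponent
\[ \theta=\frac{n(n-1)}{2n-1}=\frac n2-\frac14-\frac1{4(2n-1)};\]
see Theorem \ref{thmmain}. For example, $\theta=\frac65,\frac{12}7,\frac{20}9$ for $n=3,4,5$.

\subsubsection{} From Vishe's work we take the idea of writing the $L$-value as an integral over a long orbit, reducing the orbit modulo the arithmetic group, and treating nearby pieces together. In higher rank, this cannot be done in a single step: the unipotent orbits that produce the coefficients $\lambda(m)$ have volume far larger than $t^{n/2}$.

We therefore pass through a sequence of frequencies $T$ between $1$ and $t$. In Section \ref{sec:packets}, we attach to each of them a smooth vector of $\pi$, a ``wave packet,'' which is a short average of translates of the previous one. Once an explicit phase is removed, it varies slowly on balls of radius $T^{-1/2}$, and also along the centralizer of a regular nilpotent element. These are elementary examples of the microlocalized vectors of Nelson and Venkatesh \cite{NV,Nelson}. Interpolating such functions from one scale to the next is the principle behind butterfly algorithms \cite{CDY}. In Section \ref{sec:periods}, we express the $L$-value through about $t^{n/4}$ values of the wave packet of frequency $t$.

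\subsubsection{} The cost is then governed by the number of regions on which each wave packet has to be known. At frequency $T$, the whole automorphic quotient consists of about $T^{n(n-1)/2}$ such regions, which is acceptable up to $T=t^{2/(2n-1)}$. Beyond that point, we must show that few of them are visited. This is a problem about lattices, and it is solved in Section \ref{sec:counting}. The lattices that occur lie in a fixed product of $\RR$ and discrete subgroups, they contain a fixed vector, and cuspidality limits the gaps between their successive minima. The three conditions together give the bound $t^{\theta+\epsilon}$. Section \ref{sec:algorithm} assembles the algorithm.

The result concerns exponents only. I have made no attempt to control the implied constants, and I do not claim that $\theta$ is optimal.

\subsection{Notation}

\subsubsection{} Let $G=\GL_n(\RR)$, with $n\ge2$. Let $N$ be the upper triangular unipotent subgroup, $\n$ its Lie algebra, and $Y=\{v\in N: v_{12}=0\}$. We write $[N]$ and $[Y]$ for the quotients by the integral points, with their probability measures. The elementary matrices are $E_{ij}$, the largest modulus of an entry of $X$ is $\|X\|$, and $e(x)=e^{2\pi ix}$. We set
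\[ f=\sum_i E_{i+1,i},\qquad \ell(X)=\tr(fX)=\sum_i X_{i,i+1},\]
and let $Z$ be the centralizer of $f$ in $G$, which consists of the invertible polynomials in $f$. We also set
\[ u(x)=1+xE_{12},\quad d(\mu)=\diag(\mu,1,\dots,1),\quad D_T=\diag(T,1,T^{-1},\dots,T^{2-n}).\]
Thus, $X\mapsto D_TXD_T^{-1}$ multiplies the $(i,j)$ entry by $T^{j-i}$.

To $g\in G$ we attach the lattice $\Lambda(g)=g^{-1}\ZZ^n$. The successive minima of a lattice are denoted by $\nu_1\le\dots\le\nu_n$. Let $\mathfrak S$ be the Siegel set of all $vak$ with $v\in N$, $\|v\|\le1$, $k$ orthogonal, and $a$ positive diagonal with $a_i\ge a_{i+1}/2$. We use the following facts from reduction theory \cite{Borel}. We have $G=\GL_n(\ZZ)\mathfrak S$, and $\nu_i(\Lambda(vak))\asymp a_i^{-1}$ on $\mathfrak S$. For any Siegel set $\mathfrak S'$, only finitely many of its $\GL_n(\ZZ)$-translates meet $\mathfrak S$.

\subsubsection{} \label{sssconventions} Throughout, $t$ is large, $J>2n$ is a large fixed integer, and
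\[ R=t^{1/J},\qquad \tau=t/2\pi.\]
A quantity is \emph{negligible} if it is $O(t^{-K})$ for every $K$. We compute something \emph{accurately} if we compute it with error $O(t^{-K})$, where $K$ is fixed but as large as we please. Implied constants may depend on the cusp form, on $J$ and $K$, and on the order of any derivative in question. However, \emph{the exponents in $R^{O(1)}$ and $t^{O(1)}$ depend only on $n$}.

We need only one numerical technique. Suppose that a function $F$ on a box of bounded size satisfies $\partial^\alpha F\ll\prod_i P_i^{\alpha_i}$ for all $\alpha$, with $P_i\ge1$. Divide the box into subboxes with sides $\asymp(RP_i)^{-1}$, and interpolate on each at equally spaced nodes, by polynomials of large fixed degree. By Taylor's theorem, this gives any value of $F$ accurately, as a combination of $O(1)$ values at nodes, with bounded coefficients. Integrating, we get an accurate quadrature rule, whose weights have bounded total mass.

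\section{Wave packets} \label{sec:packets}

\subsection{The cusp form and the main theorem}

\subsubsection{} Choose a factorizable cusp form in $\pi$ which is the newvector \cite{JPSS} at every finite place, and let $\phi$ be its restriction to $G$. It is left invariant under a subgroup $\Gamma\supset N(\ZZ)$ of finite index in $\GL_n(\ZZ)$. It is bounded, and so are its derivatives under the right action of the enveloping algebra. The same is therefore true of
\[ W(g)=\int_{[N]}\phi(vg)e(-\ell(v))\,dv.\]
We choose the Archimedean component so that $W(1)=1$. The Fourier expansion in the $(1,2)$ entry reads
\begin{equation}\label{fourier}
\int_{[Y]}\phi(yg)e(-\ell(y))\,dy=\sum_{m\ne0}\frac{\lambda(|m|)}{|m|^{(n-1)/2}}\,W(d(m)g).
\end{equation}
This combines the factorization of Whittaker functions \cite{Cogdell} with the formula for the Whittaker newvector on the diagonal torus, due to Shintani in the unramified case and to Matringe and Miyauchi in general \cite{Matringe,Miyauchi}. About the coefficients, we only need $\lambda(m)\ll m$.

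As in \cite{Vishe}, we count operations on real numbers: arithmetic, comparisons, integer parts and elementary functions. The conductor, root number and gamma factors of $\pi$ are given, and values of $\phi$ are supplied on request.

\begin{theorem}\label{thmmain}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$ over $\QQ$, with $n\ge2$, and let $A,\epsilon>0$. There is a deterministic algorithm which, given $t\ge2$, computes $L(\frac12+it,\pi)$ with error $O(t^{-A})$ in
\[ O\bigl(t^{\frac{n(n-1)}{2n-1}+\epsilon}\bigr)\]
operations. It uses $O(t^\epsilon)$ values of $\phi$, each to within a fixed negative power of $t$. The implied constants depend on $\phi$, $A$ and $\epsilon$.
\end{theorem}

For negative $t$, one replaces $\pi$ by its contragredient.

\begin{remark}
Since so few values of $\phi$ are used, the running time is unaffected if each of them costs $t^{o(1)}$, or even $t^{1/2}$, operations. For a Hecke--Maass form, their natural source is the rapidly convergent Fourier--Whittaker expansion. The $t^{n/2}$ coefficients in the approximate functional equation are not assumed to be known, and the algorithm does not compute them.
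\end{remark}

\subsection{Construction of the wave packets}

\subsubsection{} Fix an explicit smooth function $w\ge0$ on $\n$, of integral $1$, supported in $\|y\|\le\frac1{10}$. For $0\le j\le J$, let $T_j=R^j$ and $\delta_j=T_j^{-1/2}$, so that $T_J=t$. Define $\Phi_0=\phi$ and
\begin{equation}\label{recursion}
\Phi_j(g)=\int_\n\Phi_{j-1}\bigl(g(1+\delta_jy)D_R^{-1}\bigr)\,e(-\ell(y)/\delta_j)\,w(y)\,dy.
\end{equation}
Each $\Phi_j$ is an average of right translates of $\phi$, hence is $\Gamma$-invariant and cuspidal. When $j$ is understood, we write $T,\delta$ for $T_j,\delta_j$.

\begin{lemma}\label{lemmaclosed}
For $j\ge1$, we have
\[ \Phi_j(g)=\int_\n\phi\bigl(g(1+\delta y)D_T^{-1}\bigr)\,e(-\ell(y)/\delta)\,w_j(y)\,dy,\]
where $w_j\ge0$ has integral $1$, bounded derivatives, and support in $\|y\|\le\frac15$. Moreover,
\begin{equation}\label{kappa}
\kappa(v):=\int_\n e(vy_{12})w_J(y)\,dy=\prod_{k=0}^{J-1}\int_\n e(R^{-k/2}vy_{12})w(y)\,dy.
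\end{equation}
\end{lemma}

\begin{proof}
Unwinding \eqref{recursion}, we find that $\Phi_j(g)$ is the average of $\phi(gvD_T^{-1})e(-T\ell(v))$ over the products
\[ v=v_0\cdots v_{j-1},\qquad v_k=D_R^{-k}(1+\delta_{j-k}y^{(k)})D_R^k,\]
where the $y^{(k)}$ are independent with density $w$. We have $v_k=1+O(\delta R^{-k/2})$, and its $(1,2)$ entry is $\delta R^{-k/2}y^{(k)}_{12}$. Write $v=1+\delta y$. When $v_1,\dots,v_{j-1}$ are fixed, $y^{(0)}\mapsto y$ is a volume-preserving affine map within $O(R^{-1/2})$ of the identity. So the density $w_j$ of $y$ is an average of such affine transforms of $w$. The last formula holds because the $(1,2)$ entries add.
\end{proof}

\subsection{Local structure}

\subsubsection{} The next proposition is the reason why interpolation is efficient. Note that $z$ ranges over a set whose size does not shrink with $T$.

\begin{proposition}\label{proplocal}
Let $1\le j\le J$. For $z\in Z$ with $\|z-1\|\le\frac12$, and $X$ any matrix with $\|X\|\le1$, set
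\[ F_g(z,X)=\Phi_j\bigl(gz(1+\delta X)\bigr)\,e(-\ell(X)/\delta).\]
Then every partial derivative of $F_g$ is bounded, uniformly in $g\in G$ and $t$.
\end{proposition}

\begin{proof}
For bounded $y\in\n$, we have $z(1+\delta X)(1+\delta y)=(1+\delta X')z$, with $X'=z(X+y+\delta Xy)z^{-1}$. Factor
\[ 1+\delta X'=(1+\delta y')(1+\delta\beta),\]
with $y'\in\n$ and $\beta$ lower triangular. Both $y'$ and $\beta$ are smooth functions of $(z,X,y,\delta)$, including at $\delta=0$, where $y'+\beta=z(X+y)z^{-1}$. Now $\ell$ vanishes on lower triangular matrices, and is invariant under conjugation by $Z$. Hence
\[ \ell(y')=\ell(X)+\ell(y)+\delta\sigma,\]
with $\sigma$ smooth. At $\delta=0$, the map $y\mapsto y'$ is affine. Its linear part is the action of $z$ on matrices modulo lower triangular ones, which is invertible. So we may take $y'$ as the variable of integration in Lemma \ref{lemmaclosed}. With $b=(1+\delta\beta)z$, this gives
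\[ F_g(z,X)=\int_\n\phi\bigl(g(1+\delta y')D_T^{-1}\cdot D_TbD_T^{-1}\bigr)\,e(-\ell(y')/\delta)\,\tilde w(z,X,y')\,dy'.\]
Here $\tilde w$ is the product of $e(\sigma)$, $w_j(y)$ and the Jacobian, and it has bounded support and derivatives. Since $b$ is lower triangular, $D_TbD_T^{-1}$ stays in a compact subset of $G$ and has bounded derivatives. It remains to differentiate under the integral, using that the right derivatives of $\phi$ are bounded.
\end{proof}

In particular, the right derivatives of $\Phi_j$ of order $k$ are $O(T^k)$.

\begin{lemma}\label{lemmacusp}
Let $j\ge1$ and $g=\gamma g'$, with $\gamma\in\GL_n(\ZZ)$ and $g'=vak\in\mathfrak S$. If $a_i/a_{i+1}>RT$ for some $i$, then $\Phi_j(g)$ is negligible.
\end{lemma}

\begin{proof}
Let $X$ range over the upper right block of size $i\times(n-i)$. The function $X\mapsto\Phi_j(\gamma(1+X)g')$ is periodic, with bounded periods, and it has mean zero by cuspidality. We have $g'^{-1}Xg'=O(\|X\|a_{i+1}/a_i)$, so its derivatives of order $k$ are $O(R^{-k})$. A periodic function of mean zero is bounded by a constant times the maximum of its derivatives of any given order.
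\end{proof}

We will call a lattice \emph{$T$-admissible} if $\nu_{i+1}\le R^2T\nu_i$ for all $i$. By the lemma, $\Phi_j(g)$ is negligible unless every lattice $h\Lambda(g)$ with $h=1+O(\delta)$ is $T$-admissible.

\section{$L$-values as unipotent periods} \label{sec:periods}

In the previous section, we constructed wave packets of increasing frequency. In this section, we show that a small number of values of the last one, $\Phi_J$, determine the $L$-value.

\subsection{Smooth sums and periods}

\subsubsection{} We use the approximate functional equation in the following form; see \cite[\S~5.2]{IK} and \cite{Harcos}:
\[ L(\tfrac12+it,\pi)=\Sigma+\varepsilon_t\overline\Sigma,\qquad \Sigma=\sum_m\lambda(m)m^{-\frac12-it}V_t(m).\]
Here $|\varepsilon_t|=1$ is given by the root number and the gamma factors, and $x^kV_t^{(k)}(x)\ll(1+x/t^{n/2})^{-K}$. The function $V_t$ is a rapidly convergent Mellin integral of a quotient of gamma factors. Thus $\varepsilon_t$, and any value of $V_t$ or of its derivatives, can be computed accurately in $R^{O(1)}$ operations.

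By a smooth partition of unity, it is enough to compute accurately $O(\log t)$ sums
\begin{equation}\label{sum}
S=\sum_m\lambda(m)m^{-\frac{n-1}2-it}U(\log m),
\end{equation}
where $U$ has bounded derivatives and support in $[\log M-1,\log M+1]$, and $1\le M\le Rt^{n/2}$. We fix one such sum for the rest of the paper.

\subsubsection{} Set
\[ g(\mu,T)=d(\mu)^{-1}u(-\tau)D_T,\qquad I(\mu)=\int_{[Y]}\Phi_J\bigl(y\,g(\mu,t)\bigr)e(-\ell(y))\,dy.\]

\begin{proposition}\label{propperiod}
There is a linear combination $U_1$ of $O(1)$ derivatives of $U$, with coefficients $O(t^{1/2})$, such that
\[ S=\int_\RR U_1(v)e^{-itv}I(e^v)\,dv+O(t^{-K}).\]
Its coefficients, and a quadrature rule for this integral with $O(Rt^{1/2})$ nodes, can be computed accurately using $R^{O(1)}t^{1/2}$ operations and $R^{O(1)}$ values of $\phi$.
\end{proposition}

\begin{proof}
Insert Lemma \ref{lemmaclosed} into $I(\mu)$, and apply \eqref{fourier}. With $\xi=m/\mu$, we have
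\[ W\bigl(d(\xi)u(-\tau)D_t(1+\delta y)D_t^{-1}\bigr)e(-\ell(y)/\delta)=e^{-it\xi}\,W(d(\xi))\,e\bigl(t^{1/2}(\xi-1)y_{12}\bigr).\]
Integration in $y$ turns the last factor into $\kappa(t^{1/2}(\xi-1))$, which is negligible unless $\xi$ is close to $1$. Hence, for $e^v\asymp M$ and up to a negligible error,
\begin{equation}\label{convolution}
e^{-itv}I(e^v)=\sum_{m\ge1}\lambda(m)m^{-\frac{n-1}2-it}\,\mathcal K(\log m-v),
\end{equation}
where $\mathcal K(\log\xi)$ is $\xi^{it}e^{-it\xi}W(d(\xi))\kappa(t^{1/2}(\xi-1))$ times a fixed smooth cutoff near $\xi=1$. The phase is stationary at $\xi=1$, so
\[ \mathcal K^{(k)}(x)\ll t^{k/2}(1+t^{1/2}|x|)^{-K}.\]

The moments $b_k=\frac1{k!}\int(-x)^k\mathcal K(x)\,dx$ are therefore $O(t^{-(k+1)/2})$. Since $W(1)=1$,
\[ t^{1/2}e^{it}b_0+O(t^{-1/2})=\int_\RR e^{-iv^2/2}\kappa(v)\,dv=\sqrt{2\pi}\,e^{-i\pi/4}\int_\n e^{2\pi^2iy_{12}^2}w_J(y)\,dy.\]
On the support of $w_J$ we have $2\pi^2y_{12}^2<1$, so $|b_0|\gg t^{-1/2}$. It follows that the inverse $\sum c_kX^k$ of the formal series $\sum b_kX^k$ has $c_k\ll t^{(1-k)/2}$. Let $U_1=\sum_{k<K'}c_kU^{(k)}$. By Taylor's theorem, $\mathcal K*U_1=U+O(t^{-K'/2})$, and both functions are supported in $\log M+O(1)$. For $K'$ large, \eqref{convolution} gives the formula for $S$.

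The right hand side of \eqref{convolution} has $k$-th derivative $O(t^{O(1)+k/2})$, so \S~\ref{sssconventions} provides the quadrature rule. Finally, the $b_k$ are integrals over $|x|\le Rt^{-1/2}$, up to negligible errors. They are computed by quadrature, using \eqref{kappa} and the definition of $W$.
\end{proof}

\subsection{Discretization of the period}

\subsubsection{} For $x=(x_3,\dots,x_n)$, let $y(x)=1+\sum_{j\ge3}x_jE_{1j}$. Let $N'\subset N$ be the subgroup with trivial first row. The $y(x)$ form a normal subgroup of $Y$, with complement $N'$. So the products $y(x)^{-1}y'$, where $x$ and the entries of $y'\in N'$ lie in $[0,1]$, form a fundamental domain for $[Y]$.

The lattice attached to $y(x)^{-1}g(\mu,T)$ will be denoted by $\Lambda_T(x,\mu)$. It consists of the vectors
\begin{equation}\label{lattice}
\Bigl(T^{-1}\bigl(\mu m_1+\tau m_2+\mu\textstyle\sum_{j\ge3}x_jm_j\bigr),\ m_2,\ Tm_3,\ \dots,\ T^{n-2}m_n\Bigr),
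\end{equation}
with $m_1,\dots,m_n\in\ZZ$. Whatever $x$ and $\mu$ are, it contains the primitive vector
\[ v_0=(\tau/T,1,0,\dots,0),\]
whose length is $\asymp t/T$ for $T\le t$.

\begin{proposition}\label{proptop}
Using $R^{O(1)}t^{n/4}$ operations and $R^{O(1)}$ values of $\phi$, one can list points $g_i\in Yg(\mu_i,t)$ with $\mu_i\asymp M$, and weights $w_i$ with $\sum|w_i|\le t^{O(1)}$, such that
\[ S=\sum_iw_i\,\Phi_J(g_i)+O(t^{-K}).\]
\end{proposition}

\begin{proof}
By Proposition \ref{propperiod}, it is enough to compute each $I(\mu)$ from $R^{O(1)}t^{(n-2)/4}$ values of $\Phi_J$. Let $g=g(\mu,t)$. We have
\[ g^{-1}y(x)g=1+\sum_{j\ge3}\mu t^{1-j}x_jE_{1j},\]
while $g^{-1}y'g-1$ is linear in the entries of $y'-1$, with coefficients $O(1/t)$. The form $\ell$ vanishes on $E_{1j}$ for $j\ge3$. So, by Proposition \ref{proplocal}, a derivative of $\Phi_J(y(x)^{-1}y'g)$ costs a factor $O(1)$ if it is taken in $y'$, and a factor $O(P_j)$ if it is taken in $x_j$, where $P_j=1+Mt^{3/2-j}$. We use the corresponding quadrature rule of \S~\ref{sssconventions}.

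Most of its nodes can be dropped. The lattice of $y(x)^{-1}y'g$ is the image of $\Lambda=\Lambda_t(x,\mu)$ under a matrix $1+O(1/t)$, so we may suppose that $\Lambda$ is $t$-admissible. Since $\nu_1\le|v_0|\ll1$, we then have $\nu_i\le Qt^{i-1}$ for all $i$, where $Q=R^{2n}<t$.

Fix $j\ge3$. By \eqref{lattice}, vectors $v_1,\dots,v_{j-1}$ realizing the first $j-1$ minima have $m_i=0$ for $i>j$. So they lie in $\Lambda\cap\RR^j$, a lattice of covolume $\mu t^{-1}\prod_{i<j}t^{i-1}$. Dividing $\det(v_1,\dots,v_{j-1},\cdot)$ by this covolume, we get a nonzero linear form $\sum_{i\le j}c_im_i$ on $\RR^j$, with $c_i\in\ZZ$, of norm at most $Q^nt/\mu$. Its values on the first and last standard basis vectors give
\begin{equation}\label{majorarc}
|c_1|\le Q^n,\qquad |c_j-c_1x_j|\le Q^nt^{j-1}/\mu.
\end{equation}
If $c_1=0$, then some $c_i$ with $2\le i\le j$ is nonzero, and the value on the $i$-th basis vector gives $Q^nt^{j-1}/\mu\ge1$. In either case, $x_j$ lies within $Q^nt^{j-1}/\mu$ of a fraction with denominator at most $Q^n$.

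We keep only the nodes with this property for every $j$. They can be listed one coordinate at a time. For $j\ge\frac{n+3}2$ we have $P_j\ll R$, so there are $R^{O(1)}$ choices for $x_j$. For every $j$ there are at most $R^{O(1)}t^{1/2}$ choices: this is clear if $P_j\le2$, and otherwise $P_jt^{j-1}/M\ll t^{1/2}$. As at most $\frac{n-2}2$ indices satisfy $3\le j<\frac{n+3}2$, the claim follows.
\end{proof}

\section{Counting lattices} \label{sec:counting}

Evaluating $\Phi_J$ at the points of Proposition \ref{proptop} will lead us, at frequency $T$, to lattices close to those of \eqref{lattice}. In this section, we bound the number of these lattices, up to small deformations. Let $\delta=T^{-1/2}$. By a \emph{ball}, we mean a set of lattices of the form $\{h\Lambda_0: \|h-1\|\le C\delta\}$, with $C=O(1)$. The aim is the following bound, in which
\[ T_*=t^{2/(2n-1)}.\]

\subsection{Statement, and lattices with integral coordinates}

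\begin{theorem}\label{thmcount}
For $T_*\le T\le t$, the $T$-admissible lattices $\Lambda_T(x,\mu)$, with $x\in\RR^{n-2}$ and $\mu\asymp M$, can be covered by $O(t^{\theta+\epsilon_J})$ balls. Here $\epsilon_J$ depends only on $n$ and $J$, and tends to $0$ as $J\to\infty$.
\end{theorem}

The proof will occupy the rest of this section.

\subsubsection{} We write $x^+=\max(x,0)$ and $\br x=\min(\frac12,x^+)$, so that
\begin{equation}\label{bracket}
\tfrac12-\br x=\br{\tfrac12-x},\qquad \sum_{k\ge0}\br{x-\tfrac k2}=x^+.
\end{equation}
Consider a lattice contained in
\begin{equation}\label{ambient}
\RR\times\ZZ\times T\ZZ\times\dots\times T^{n-2}\ZZ,
\end{equation}
with minima $\nu_i=T^{s_i}$, and set $r_i=s_i+2-i$. For $i\ge2$, among any $i$ independent vectors, one has a nonzero coordinate of index at least $i$. Hence $r_i\ge0$. Define
\[ e_l=\sum_{j=l}^n\br{r_l+l-j}+\sum_{i=l+1}^n\br{s_l+\tfrac12-s_i}.\]
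Since $s_i\ge i-2$, the terms of the second sum are at most $\br{r_l+l-i+\frac12}$. By \eqref{bracket}, therefore,
\begin{equation}\label{el}
e_l\le\min(r_l^+,\ n-l+\tfrac12).
\end{equation}

\begin{lemma}\label{lemmaintegral}
For such $s_1,\dots,s_n$, the lattices contained in \eqref{ambient} with $\nu_i\asymp T^{s_i}$ can be covered by $O(T^{E_1})$ balls, where
\[ E_1=\tfrac12-\br{r_1}+\sum_{l=1}^ne_l.\]
This also holds for $n=1$.
\end{lemma}

\begin{proof}
We bound the size of a family of such lattices, no two of which differ by a matrix $h$ with $\|h-1\|\le\delta$. Call a basis $v_1,\dots,v_n$ \emph{good} if $|v_i|\le CT^{s_i}$, with $C$ a large constant. By Minkowski's second theorem, the vectors $T^{-s_i}v_i$ of a good basis form a bounded matrix with bounded inverse. The \emph{record} of a good basis lists, for each $i$, the cube containing $v_i$ in the standard grid of side $c\delta T^{s_i}$. If $c$ is small, different lattices of the family cannot have good bases with the same record.

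In the record of $v_i$, the first coordinate takes $O(T^{1/2})$ values, and the $j$-th coordinate, for $j\ge2$, takes $O(T^{\br{s_i+2-j}})$ values.

On the other hand, every lattice has many records. Starting from a reduced basis, replace each $v_i$ by $v_i+\sum_{l<i}c_{il}v_l$, with integers $0\le c_{il}\le T^{s_i-s_l}$. These bases are good. If two of them have the same record, their coefficients $c_{il}$ differ by $O(\delta T^{s_i-s_l})$. So we obtain $\gg\prod_{l<i}T^{\br{s_i-s_l}}$ records.

The size of the family is thus $O(T^E)$, with
\[ E=\sum_{i=1}^n\Bigl(\tfrac12+\sum_{j=2}^n\br{s_i+2-j}\Bigr)-\sum_{l<i}\br{s_i-s_l}.\]
For $i\ge2$, the term $\frac12$ and the terms with $j<i$ add up to at most $\frac{i-1}2$. We distribute this over the pairs $l<i$, and apply the first identity of \eqref{bracket}. This gives $E\le E_1$.
\end{proof}

\subsection{The effect of the fixed vector}

\subsubsection{} Write $t=T^q$ and $p=q+\frac12$, so that $1\le q\le n-\frac12$. For $\Lambda=\Lambda_T(x,\mu)$, let $\Lambda'$ be its orthogonal projection to $v_0^\perp$. We sort the lattices into $O((\log t)^{2n})$ classes, according to the dyadic sizes of the minima of $\Lambda$ and $\Lambda'$. Fix a class, and let $T^{s_i}$, $T^{s_i'}$ be these minima for one of its members.

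Let $k$ be the number of indices with $s_i\le p-1$. Since $\nu_1\le|v_0|\asymp T^{p-3/2}$, we have $k\ge1$.

\begin{lemma}\label{lemmavector}
The class can be covered by $O(T^{E_2})$ balls, where
\[ E_2=\sum_{i=1}^{k-1}(p-i)+\sum_{i=k+1}^n\min(r_i,\ n-i+\tfrac12).\]
\end{lemma}

\begin{proof}
Choose a unit vector orthogonal to $v_0$ in the first coordinate plane, and complete it by the last $n-2$ standard basis vectors. In these coordinates, $T^{-1}\Lambda'$ lies in the group \eqref{ambient} for dimension $n-1$, and its parameters are $r'_i=s'_i+1-i$. By Lemma \ref{lemmaintegral} and \eqref{el}, the lattices $\Lambda'$ are covered by a number of balls whose exponent is
\begin{equation}\label{base}
\tfrac12-\br{r'_1}+\sum_{i=1}^{n-1}\min\bigl((r'_i)^+,\ n-i-\tfrac12\bigr).
\end{equation}

Fix one of these balls, and a reduced basis of its center. Every $\Lambda'$ in the ball inherits a basis $v'_i$, and $\Lambda$ has a basis consisting of $v_0$ and vectors $v'_i+\xi_iv_0$, with $\xi_i\in\RR/\ZZ$. If we confine each $\xi_i$ to an interval of length $\delta T^{s'_i}/|v_0|$, then $\Lambda$ is confined to a ball. The number of intervals needed for $\xi_i$ has exponent
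\begin{equation}\label{fiber}
(p-i-r'_i)^+.
\end{equation}

We have $\nu_i(\Lambda')\le\nu_{i+1}(\Lambda)\le\nu_i(\Lambda')+|v_0|$. For $i\ge k$, we also have $\nu_{i+1}(\Lambda)\gg T^{1/2}|v_0|$, so $r'_i=r_{i+1}+O(1/\log T)$. Such an index contributes $\min(r_{i+1},n-i-\frac12)$ to \eqref{base}, and nothing to \eqref{fiber}, up to $O(1/\log T)$. When $k=1$, the term $\frac12-\br{r_1'}$ is of that size too, because $r_2=s_2>p-1\ge\frac12$.

For $i<k$, we have $r'_i\le p-i$. If $i\ge2$, or if $i=1$ and $r'_1\ge\frac12$, the two contributions of the index $i$ add up to at most $r'_i+(p-i-r'_i)=p-i$.

There remains the case $i=1<k$ with $r'_1<\frac12$, where the contribution to \eqref{base} is $\frac12$. Now $|v'_1|<T$, so $\pm v'_1$ is the projection of $(\mu/T,0,\dots,0)$. Its length is $\mu/(T|v_0|)\asymp\mu/t$, so the ball determines $\mu$ up to a factor $1+O(\delta)$. Since $\xi_1=\pm\mu\tau/(T|v_0|)^2$ also has size $\mu/t\asymp T^{s_1'}$, it is determined to within $O(\delta T^{s'_1})$. Hence only $O(|v_0|)$ intervals are needed for $\xi_1$, and the total contribution is $\frac12+(p-\frac32)=p-1$.
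\end{proof}

\begin{example}
Let $n=3$, $M=t^{3/2}$ and $T=T_*=t^{2/5}$, and take a class in which both minima of $\Lambda'$ have size $t^{9/20}$. There are $t^{1/2}$ balls for $\Lambda'$, and $t^{7/20}$ intervals for each of $\xi_1,\xi_2$. The total is $t^{6/5}=T_*^3$, which is also the number of regions needed for the whole quotient at this frequency. This balance is what determines $T_*$.
\end{example}

\subsection{Comparison of the two bounds}

\subsubsection{} Admissibility says that the $r_i$ are nonincreasing, up to a small error. Under this condition, at least one of our two bounds is always good.

\begin{lemma}\label{lemmaoptimize}
Let $1\le q\le n-\frac12$, $p=q+\frac12$ and $1\le k\le n$. Suppose that real numbers $s_i$ and $r_i=s_i+2-i$ satisfy
\[ s_1\le\dots\le s_n,\qquad r_1\ge\dots\ge r_n\ge0,\qquad \sum_ir_i\le\frac{nq}2,\qquad s_k\le p-1\le s_{k+1},\]
where the last inequality is omitted if $k=n$. Then
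\[ \min(E_1,E_2)\le\frac{nq}2-\frac p4\le\theta q.\]
\end{lemma}

\begin{proof}
The second inequality is equivalent to $q\le n-\frac12$. For the first, we distinguish three cases.

\emph{Case 1: $k=n$.} Since $p\le n$,
\[ E_2=(n-1)\Bigl(p-\frac n2\Bigr)=\frac{nq}2-\frac p4-(n-p)\Bigl(\frac n2-\frac34\Bigr)\le\frac{nq}2-\frac p4.\]

\emph{Case 2: $k<n$ and $r_{k+1}\le q/2$.} Let $\rho=\min(\frac q2,n-k-\frac12)$, so that $\frac12\le\rho\le\frac q2$. The second sum in $E_2$ is at most
\[ \sum_{j=1}^{n-k}\min(\rho,j-\tfrac12)=\rho(n-k)-\sum_{j\ge1}(\rho-j+\tfrac12)^+\le\rho(n-k)-\frac{\rho^2}2+\frac18.\]
With $\alpha=p-k+\frac12$, the first sum is $\frac12(q^2-\alpha^2)$. Therefore,
\[ 2E_2\le q^2-(\alpha-\rho)^2-\rho+2\rho(n-p)+\tfrac14\le q^2+q(n-p)-\tfrac14=nq-\frac p2.\]

\emph{Case 3: $k<n$ and $r_{k+1}>q/2$.} Then $r_l>q/2\ge\frac12$ for all $l\le k+1$. For $l\le k$, let $\Delta_l=p-1-s_l\ge0$, and let $\Delta$ be their sum. Since $r_l=p+1-l-\Delta_l$, we have
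\[ E_2\le\sum_ir_i-p+\Delta.\]
So we may assume that $\Delta>3p/4$. We will deduce that $\sum_l(r_l-e_l)\ge p/4$. As $E_1=\sum_le_l$ here, this will finish the proof.

We have $\Delta_l<\frac q2+\frac32-l$. If $q\le\frac32$, this gives $\Delta\le q\le3p/4$, contrary to our assumption. Hence $q>\frac32$ and $p>2$. Consecutive $s_i$ differ by at most $1$, so $k=1$ would give $\Delta\le1$. Hence $k\ge2$, and $\Delta_1\le\Delta_2+1\le\Delta-\Delta_1+1$. It follows that
\begin{equation}\label{rest}
\Delta-\Delta_1\ge\frac{\Delta-1}2\ge\frac p8.
\end{equation}

Let $H(x)=\sum_{j\ge0}\br{x-j}$. This function is nondecreasing and $1$-Lipschitz, and $H(x)\ge\max(\br x,x/2)$ for $x\ge0$. With $x=\frac{q-1}2\ge\frac14$, we have $\frac p8=\frac x4+\frac3{16}$. Considering the ranges $x\le\frac12$, $\frac12\le x\le\frac34$ and $x\ge\frac34$, we see that $H(\frac{q-1}2)\ge\frac p8$.

I claim that
\begin{equation}\label{loss}
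r_l-e_l\ge\min(\Delta_l,\,p/8)\qquad(l\le k).
\end{equation}
Fix $l$, and let $y_i=s_i-s_l$. By \eqref{bracket},
\[ r_l-e_l\ge\sum_{i>l}\Bigl(\br{s_l+\tfrac52-i}-\br{\tfrac12-y_i}\Bigr).\]
Here $i$ runs over all integers greater than $l$, and the second bracket is omitted for $i>n$. All terms are nonnegative. For $i\le n$, we have $s_l+\frac52-i=r_i+\frac12-y_i$. So, if $i\le k+1$ and $y_i\le\frac12$, the $i$-th term equals $y_i$.

If $y_{k+1}\le\frac12$, we conclude that $r_l-e_l\ge y_{k+1}\ge\Delta_l$. Otherwise, let $i\le k+1$ be the first index with $y_i>\frac12$. Since $y_i\le y_{i-1}+1$, the terms from the $i$-th onward add up to
\[ H(r_i+\tfrac12-y_i)\ge H\bigl(\tfrac{q-1}2-y_{i-1}\bigr)\ge\frac p8-y_{i-1}.\]
Either $i-1=l$ and $y_{i-1}=0$, or the preceding term is $y_{i-1}$. This proves \eqref{loss}.

Finally, $r_l-e_l\ge0$ for all $l$, by \eqref{el}. If $\Delta_1\le p/8$, then the same holds for every $\Delta_l$, and \eqref{loss} gives $\sum_l(r_l-e_l)\ge\Delta\ge p/4$. If $\Delta_1>p/8$, then \eqref{loss} and \eqref{rest} give $\sum_l(r_l-e_l)\ge p/8+\min(\Delta-\Delta_1,p/8)=p/4$.
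\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcount}]
Take an admissible member of a class, and its parameters $s_i$. Admissibility gives $r_{i+1}\le r_i+2n/J$. The covolume of \eqref{lattice} gives $T^{\sum r_i}\asymp M\le Rt^{n/2}$. So, for large $t$, the hypotheses of Lemma \ref{lemmaoptimize} hold up to errors of at most $2n/J$.

For each $k$, these relaxed hypotheses define a compact set of parameters $(q,s_1,\dots,s_n)$. As $J\to\infty$, these sets decrease to the one considered in the lemma. The function $\min(E_1,E_2)-\theta q$ is continuous, so its maximum over the relaxed set is at most a number which tends to $0$. We conclude by Lemmas \ref{lemmaintegral} and \ref{lemmavector}, summing over the classes.
\end{proof}

\section{The algorithm} \label{sec:algorithm}

We now evaluate $\Phi_J$ by running the recursion \eqref{recursion} downward, and storing one interpolation table for each region that we meet. Regions will be recognized by their labels.

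\subsection{Labels}

\subsubsection{} Let $1\le j\le J$, and $g\in G$ with $\|g^{\pm1}\|\le t^{O(1)}$. In $O((\log t)^{O(1)})$ operations, lattice reduction \cite{LLL} writes $g=\gamma g'$, with $\gamma\in\GL_n(\ZZ)$ and $g'=vak\in\mathfrak S$. Let $\hat a$ be obtained from $a$ by rounding each entry down to a power of $2$. Then $\omega=\hat a^{-1}g'$ lies in a fixed compact subset of $G$.

Write $[X]_\eta$ for the cube of the standard grid of side $\eta$ that contains the matrix $X$, and let $c>0$ be a small constant. The \emph{label} of $g$ at level $j$ is
\[ \begin{cases}
\bigl(\Gamma\gamma,\ \hat a,\ [\omega]_{c\delta}\bigr)&\text{if }T>T_*,\\[2pt]
\bigl(\Gamma\gamma,\ \hat a,\ [\omega]_c,\ [\omega f\omega^{-1}]_{c\delta}\bigr)&\text{if }T\le T_*.
\end{cases}\]

\begin{lemma}\label{lemmalabels}
\begin{enumerate}[(a)]
\item If $g$ and $g_0$ have the same label, one can compute in $O(1)$ operations an element $z\in Z$ and a matrix $X$, with $\|z-1\|\le\frac12$ and $\|X\|\le1$, such that $g\in\Gamma g_0z(1+\delta X)$. If $T>T_*$, one can take $z=1$.
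\item If $T\le T_*$, the number of labels is $O(T^{n(n-1)/2}(\log t)^n)$.
\item If $T>T_*$, the elements $g$ whose lattices $\Lambda(g)$ lie in a given ball have $O(1)$ labels.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $g\in\Gamma g_0h$, with $h=\omega_0^{-1}\omega$. If $T>T_*$, then $h=1+O(c\delta)$. If $T\le T_*$, then $h=1+O(c)$ and $hf-fh=O(c\delta)$. Let $z=\sum_ih_{i1}f^{i-1}$, which has the same first column as $h$. Each later column of $h$ is $f$ times the preceding one, up to $O(c\delta)$. So $h=z+O(c\delta)$.

(b) There are $O((\log t)^n)$ choices for $\hat a$. The matrix $\omega f\omega^{-1}$ lies in a compact part of the conjugacy class of $f$, which has dimension $n(n-1)$. This part meets $O(\delta^{-n(n-1)})$ cubes.

(c) The elements in question lie in the sets $\GL_n(\ZZ)g_1h$, with $g_1=vak\in\mathfrak S$ fixed and $h=1+O(\delta)$. Write $khk^{-1}=v_1a_1k_1$, with all three factors $1+O(\delta)$. Then
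\[ g_1h=v(av_1a^{-1})\cdot aa_1\cdot k_1k.\]
Let $\mathcal A$ stand for the strictly upper triangular matrices whose $(i,l)$ entry is $O(\delta a_i/a_l)$. This class is stable under products, and under multiplication on either side by bounded upper triangular matrices. Thus $v(av_1a^{-1})\in v+\mathcal A$.

We reduce the entries of this matrix one at a time, in order of increasing $l-i$. If the current $(i,l)$ entry $x$ has $|x|>2$, then $x\ll|x-v_{il}|\ll\delta a_i/a_l$. We then multiply on the left by $1-\lfloor x\rfloor E_{il}$, which lies in $N(\ZZ)\cap(1+\mathcal A)$. In the end, we reach $v''\in v+\mathcal A$ with $\|v''\|\le2$.

The element $g''=v''aa_1k_1k$ of $N(\ZZ)g_1h$ lies in a fixed larger Siegel set, and $g_1^{-1}g''=1+O(\delta)$. So the reduced form $g'$ of any element in question lies in $\gamma_1g_1(1+O(\delta))$, with $\gamma_1$ in a fixed finite set. For each $\gamma_1$, there are $O(1)$ choices for $\hat a$. For each of those, $\omega$ varies in a set of diameter $O(\delta)$.
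\end{proof}

\subsection{The recursion}

\subsubsection{} \label{sssquadrature} We first check that \eqref{recursion} can be computed accurately from $R^{O(1)}$ values of $\Phi_{j-1}$. Given $y_0$ in the support of $w$ and a small $y_1\in\n$, we have
\[ (1+\delta_j(y_0+y_1))D_R^{-1}=(1+\delta_jy_0)D_R^{-1}(1+\delta_{j-1}X),\]
where $X=R^{-1/2}D_R(1+\delta_jy_0)^{-1}y_1D_R^{-1}$. This is linear in $y_1$, with coefficients $O(R^n)$, and $\ell(X)/\delta_{j-1}=\ell(y_1)/\delta_j$. By Proposition \ref{proplocal}, or directly when $j=1$, the derivatives of order $k$ of the integrand of \eqref{recursion} are $O(R^{nk})$. So \S~\ref{sssconventions} applies.

\subsubsection{} A \emph{request} $(j,g)$ for the value $\Phi_j(g)$ is answered as follows.
\begin{enumerate}[(1)]
\item If $j=0$, return $\phi(g)$.
\item Otherwise, reduce $g$. If $a_i/a_{i+1}>RT$ for some $i$, return $0$.
\item Compute the label of $g$, and look it up in a sorted dictionary for level $j$. If it is new, store it together with the point $g_0=g$, and with a table of the values of $F_{g_0}(z,X)$ at the $R^{O(1)}$ interpolation nodes of \S~\ref{sssconventions}. When $T>T_*$, tabulate only $z=1$. Each entry is computed as in \S~\ref{sssquadrature}, by requests at level $j-1$.
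\item With $g_0$ the point stored for this label, find $z$ and $X$ as in Lemma \ref{lemmalabels}(a). Interpolate $F_{g_0}(z,X)$ from the table, and return its product with $e(\ell(X)/\delta)$.
\end{enumerate}

By Lemma \ref{lemmacusp} and Proposition \ref{proplocal}, the error at level $j$ is at most a constant times the error at level $j-1$, plus $O(t^{-K})$. There are only $J$ levels, so all requests are answered accurately.

We start with the requests $(J,g_i)$ of Proposition \ref{proptop}. Each level multiplies the points by matrices $h$ with $\|h^{\pm1}\|\le R^{O(1)}$, so all points that occur satisfy $\|g^{\pm1}\|\le t^{O(1)}$.

\begin{lemma}\label{lemmasupport}
If $(j,g)$ is requested and $T=T_j>T_*$, then $\Lambda(g)=h\Lambda_T(x,\mu)$ for some $h=1+O(\delta)$, $x\in\RR^{n-2}$ and $\mu\asymp M$.
\end{lemma}

\begin{proof}
We show by descending induction on $j$ that
\begin{equation}\label{invariant}
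g\in Y\,d(\mu)^{-1}u(-\tau')D_T\,(1+O(\delta)),\qquad \mu\asymp M,\quad \tau'=\tau+O(t^{1/2}).
\end{equation}
This holds for $j=J$. Suppose that it holds at a level with $T>T_*$. The points requested at the next level have the form $g_0(1+\delta X)(1+\delta y)D_R^{-1}$, with $g_0$ as in \eqref{invariant}. Hence they lie in
\[ Y\,d(\mu)^{-1}u(-\tau')D_T\,v\,b\,D_R^{-1},\]
with $v\in N$ and $b$ lower triangular, both $1+O(\delta)$. The element $D_TvD_T^{-1}\in N$ has $(1,2)$ entry $O(T^{1/2})$. As $Y$ is normalized by $N$ and by $d(\mu)$, this element can be absorbed into $Y$ and $\tau'$. Moreover, $D_RbD_R^{-1}=1+O(\delta)$. This proves \eqref{invariant} at the next level.

Now $u(-\tau')=d(\tau'/\tau)u(-\tau)d(\tau'/\tau)^{-1}$, and $d(\tau'/\tau)=1+O(\delta)$. So we may take $\tau'=\tau$, after changing $\mu$ by a bounded factor. Modulo $Y(\ZZ)$, the factor in $Y$ is $y(x)^{-1}y'$, with $y'\in N'$ bounded. Moving $y'$ to the right of $d(\mu)^{-1}u(-\tau)$ only changes $x$, and $D_T^{-1}y'D_T=1+O(1/T)$.
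\end{proof}

\subsection{Completion of the proof of Theorem \ref{thmmain}}

We count the tables that are built at level $j$. If $T\le T_*$, Lemma \ref{lemmalabels}(b) bounds their number by $O(t^\theta(\log t)^n)$, since $T_*^{n(n-1)/2}=t^\theta$.

If $T>T_*$, a table is built only for points that pass the test in step (2). For such a point, the lattice $\Lambda_T(x,\mu)$ of Lemma \ref{lemmasupport} is $T$-admissible. By Theorem \ref{thmcount} and Lemma \ref{lemmalabels}(c), there are $O(t^{\theta+\epsilon_J})$ tables.

Each table generates $R^{O(1)}$ requests at the next level. At the top level there are $R^{O(1)}t^{n/4}$ requests, and $n/4\le\theta$. Apart from the construction of tables, a request costs $O((\log t)^{O(1)})$ operations. Hence the sum \eqref{sum} is computed accurately in
\[ O\bigl(R^{O(1)}t^{\theta+\epsilon_J}\bigr)\]
operations. There are only $R^{O(1)}$ tables at level $1$, by Lemma \ref{lemmalabels}(b), so only $R^{O(1)}$ values of $\phi$ are used.

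Finally, $L(\frac12+it,\pi)$ is obtained from $O(\log t)$ such sums and their conjugates, with coefficients of size $t^{O(1)}$. Recall that $R=t^{1/J}$, and that the exponents in $R^{O(1)}$ depend only on $n$. We choose $J$ large in terms of $\epsilon$, and then $K$ large in terms of $A$. \qed

\end{document}
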